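# A generalized Springer correspondence for symmetric spaces and polar representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every visible polar representation, we prove that the Fourier transform of nearby cycles is left and right adjoint to restriction to a slice. We deduce a parametrization of all character sheaves by bi-orbital sheaves on slices and simple modules of Hecke algebras. This covers all symmetric pairs and all cyclically graded Lie algebras, without case analysis. For symmetric pairs the Hecke parameters are ±1, and the parametrization extends to the symmetric variety itself. As applications, we settle the nearby cycle conjecture of Bellamy, Nevins and Stafford and answer their question about the kernel of the radial parts map.

## 1. Introduction

Let $G$ be a complex reductive group, possibly disconnected, and let $V$ be a representation with quotient map $\pi:V\to V/\!/G$. We assume that $V$ is *polar* [DK] and *visible*, meaning that its nullcone has finitely many orbits. Examples are adjoint representations, isotropy representations of symmetric pairs, and Vinberg's representations $(G_0,\mathfrak g_1)$ attached to cyclic gradings.

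Let $\mathcal C(G,V)$ be the category of equivariant perverse sheaves on $V$ whose singular support consists of nilpotent covectors. Its simple objects are the *character sheaves*. They are the Fourier transforms of the IC sheaves of nilpotent orbits in $V^*$, and they include the constituents of Harish-Chandra's invariant holonomic system at eigenvalue zero. The basic problem is to describe them on $V$ itself, by supports and local systems. For $V=\mathfrak g$, the answer is Lusztig's generalized Springer correspondence [Lu]; see also [HK].

### Previous results

- Grinberg [Gr] computed the Fourier transform of the nearby cycles of $\pi$. Grinberg, Vilonen and Xue [GVX] treated rank one local systems on the generic fibre, for stable $V$ under additional hypotheses.
- Bellamy, Nevins and Stafford [BNS] proved that the Harish-Chandra module is a projective and injective minimal extension. They assume that $V$ is stable and that an associated spherical Cherednik algebra is simple. They conjectured that this module is Grinberg's sheaf.
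- All character sheaves were determined for classical symmetric pairs by explicit construction and counting, in [CVX, VX] and their sequels.
- For graded Lie algebras, Liu, Tsai, Vilonen and Xue [LTVX] obtained the *cuspidal* character sheaves, those not arising from parabolic induction, from nearby cycles of "nil-supercuspidal" data. For these data they proved a numerical adjunction formula, projectivity and injectivity. They describe the classification of cuspidals as a first step towards a generalized Springer theory. See also [LVX, X].

### New results

Fix a Cartan subspace $\mathfrak h\subset V$ and a point $a\in\mathfrak h$. Let $L=G_a$, and let $V_L$ be the slice representation, with nullcone $\mathcal N_L$. Write $V_L=\mathfrak z\oplus V'$ as an $L$-module, where $\mathfrak z=V_L^L\subset\mathfrak h$. Let $\varepsilon=\det(\mathfrak g/\mathfrak l)$, a character of $L$ with values $\pm1$. We study two functors.

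- $\operatorname{Res}_a:\mathcal C(G,V)\to\mathcal C(L,V_L)$ restricts to the slice and specializes at $a$.
- $\operatorname{Ind}_a:\mathcal C(L,V_L)\to\mathcal C(G,V)$ first applies Fourier transform and twists by $\varepsilon$. It regards the result as a sheaf on the fibre of $V^*\to V^*/\!/G$ corresponding to $a$. It then takes nearby cycles as this fibre is contracted to the nullcone, and transforms back.

**Theorem A.** *The functors $\operatorname{Ind}_a$ and $\operatorname{Res}_a$ are exact, and each is left and right adjoint to the other.*

Put
$$\mathfrak z^\circ=\{b\in\mathfrak z:G_b=L\},\qquad \Gamma=N_G(\mathfrak z),\qquad W_L=\Gamma/L.$$
Then $S=\pi(\mathfrak z^\circ)\cong\mathfrak z^\circ/W_L$ is a stratum of $V/\!/G$. Call $F\in\mathcal C(L,V')$ *bi-orbital* if it is supported on $\mathcal N_L$. We identify $\mathcal C(L,V')$ with $\mathcal C(L,V_L)$ by pullback.

For simple bi-orbital $F$, let $W_F\subset W_L$ be its stabilizer, and let $B_F=\pi_1(\mathfrak z^\circ/W_F)$. Intertwiners of $F$ define a 2-cocycle $c$ on $W_F$. Every finite-dimensional module $\rho$ over the twisted group algebra $\mathbb C_c[B_F]$ gives a perverse sheaf on $\pi^{-1}(S)$, as explained in §5.1. Denote its minimal extension by $\operatorname{IC}(L,F,\rho)$.

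A *wall* is a hyperplane $H$ of $\mathfrak z$ disjoint from $\mathfrak z^\circ$. Let $e_H$ be the order of its pointwise stabilizer in $W_F$. Let $T_H\in\mathbb C_c[B_F]$ represent a small loop around the image of $H$.

**Theorem B (generalized Springer correspondence).** *For simple bi-orbital $F$, put $\mathcal H(L,F)=\operatorname{End}(\operatorname{Ind}_aF)^{\rm op}$.*

1. *The algebra $\mathcal H(L,F)$ is a quotient of $\mathbb C_c[B_F]$ of dimension $|W_F|$, and $\operatorname{Ind}_aF\cong\operatorname{IC}(L,F,\mathcal H(L,F))$.*
2. *The map $\rho\mapsto\operatorname{IC}(L,F,\rho)$ gives a bijection*
$$\bigsqcup_S\ \bigsqcup_{F\bmod W_L}\operatorname{Irr}\mathcal H(L,F)\ \xrightarrow{\ \sim\ }\ \{\text{character sheaves on }V\}.$$
3. *For each wall there is a polynomial $p_H$ of degree $e_H$, depending only on $F$ and the slice along $H$. A finite-dimensional $\mathbb C_c[B_F]$-module factors through $\mathcal H(L,F)$ if and only if every $p_H(T_H)$ acts by zero.*

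Now let $\theta$ be an involution of a connected reductive group $\widetilde G$, with $(-1)$-eigenspace $\mathfrak p\subset\operatorname{Lie}\widetilde G$.

**Theorem C (symmetric spaces).**

1. *Let $V=\mathfrak p$ and let $G$ be an open subgroup of $\widetilde G^\theta$. Write $W_F=W^\circ\rtimes C$, where $W^\circ$ is the reflection subgroup and $C$ stabilizes a chamber. Then $\mathcal H(L,F)$ is a twisted extended Iwahori–Hecke algebra. It has a basis $T_wT_\gamma$, with $w\in W^\circ$ and $\gamma\in C$. Its generators satisfy the relations of $\operatorname{Br}(W^\circ)\rtimes C$ up to nonzero scalars, and*
$$(T_s-q_s)(T_s+1)=0,\qquad q_s\in\{1,-1\}.$$
2. *The simple $\widetilde G^\theta$-equivariant perverse sheaves with nilpotent singular support on $\widetilde G/\widetilde G^\theta$ have the analogous parametrization. The space $\mathfrak z$ is replaced by a translated subtorus $Z$, and $\rho$ runs over the finite-dimensional simple modules of*
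$$\mathbb C_c[\pi_1(Z^\circ/W_F)]/(p_H(T_H)).$$
*Each $p_H$ is linear or, after rescaling $T_H$, equals $T^2-1$ or $(T+1)^2$.*

The sheaves in part 2 were introduced by Ginzburg [Gi]; precise notation is in §6.2. Section 7 gives the applications to [BNS].

These theorems take the bi-orbital sheaves as input, as Harish-Chandra theory takes cuspidal representations. We do not list those sheaves or compute $c$ and $p_H$ in individual cases.

Our completion functors imitate Bezrukavnikov–Etingof [BE]. Theorems B and C are modelled on [HL, LSA], and the extension argument in §5.4 follows an idea of Losev [Lo]. The key step is Proposition 4, which identifies two dualities by integrating Kashiwara's distribution-valued pairing against a Gaussian. Integrating that pairing to obtain Hermitian forms is an idea of Schmid and Vilonen [SV].

## 2. Geometry

Write $I=\mathbb C[V]^G$ and $J=\mathbb C[V^*]^G$, with augmentation ideals $I_+$ and $J_+$. For a rational $G$-module $N$ and a finite-dimensional representation $\sigma$, put $N_\sigma=\operatorname{Hom}_G(\sigma,N)$. We pass freely between perverse sheaves and regular holonomic $\mathcal D$-modules.

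### 2.1. Slices and strata

Fix a maximal compact subgroup $K\subset G$ and a $K$-invariant Hermitian product on $V$. Write $\bar v=(\,\cdot\,,v)\in V^*$. By [DK, §2], we can choose $\mathfrak h$ with the following properties:

- $\mathfrak h\perp\mathfrak g\mathfrak h$, and $\mathfrak g\mathfrak h=\mathfrak gv$ for generic $v\in\mathfrak h$;
- the closed orbits are exactly those meeting $\mathfrak h$;
- $\mathfrak h\to V/\!/G$ is the quotient by a finite group.

The same holds for $\bar{\mathfrak h}\subset V^*$.

We take $V_L=(\mathfrak ga)^\perp$. This is a visible polar representation of $L$, with the same Cartan subspace $\mathfrak h$. Luna's slice theorem gives a saturated affine neighbourhood $U\subset V_L$ of $a$ such that $G\times_LU\to V$ is the base change of an étale map $U/\!/L\to V/\!/G$.

Let $\mu^{-1}(0)=\{(v,\xi):\xi(\mathfrak gv)=0\}\subset T^*V$. Restriction of covectors gives an $L$-equivariant isomorphism
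$$\{(u,\xi)\in\mu^{-1}(0):u\in U\}\ \cong\ \mu_L^{-1}(0)\cap T^*U. \tag{1}$$
It is the identity on $(\mathfrak h\cap U)\times\bar{\mathfrak h}$.

For generic $v\in\mathfrak h\cap U$ we have $\dim\mathfrak gv=\dim\mathfrak ga+\dim\mathfrak lv$. Hence $\mathfrak g\mathfrak h=\mathfrak ga\oplus\mathfrak l\mathfrak h$ orthogonally, and
$$V_L=(\mathfrak g\mathfrak h)^\perp\oplus\mathfrak l\mathfrak h.$$
Thus the slice depends only on $L$, and taking slices is transitive. Also $\mathfrak z=\mathfrak h^L$, because closed $L$-orbits in $V_L$ meet $\mathfrak h$.

Suppose $gb=b'$ with $b,b'\in\mathfrak z^\circ$. Then $g$ normalizes $L$, and $g\in KL$ by the Kempf–Ness theorem. So $g$ preserves $V_L$, $\mathfrak z$ and $V'$. It follows that $W_L$ is finite and acts freely on $\mathfrak z^\circ$, with quotient $S$. The slice theorem now gives
$$\pi^{-1}(S)\cong G\times_\Gamma(\mathfrak z^\circ\times\mathcal N_L). \tag{2}$$
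The sets $S$ are the finitely many components of the Luna strata. We have $\bar S=\pi(\mathfrak z)$, and $\mathfrak z\setminus\mathfrak z^\circ$ is a finite union of subspaces $\mathfrak h^M$, for larger stabilizers $M$.

### 2.2. Closed orbits in the moment fibre

For results on the following question, in particular for Vinberg's representations, see [BLLT].

**Lemma 1.** *Every closed orbit in $\mu^{-1}(0)$ meets $\mathfrak h\times\bar{\mathfrak h}$. Consequently $\mathbb C[\mu^{-1}(0)]^G$ is finite over $I\otimes J$.*

*Proof.* Use noetherian induction on $G$. After splitting off $V^G$, assume $V^G=0$. Points of $\mathfrak h\times\bar{\mathfrak h}$ are minimal vectors, so their orbits are closed. The map $\mathfrak h\times\bar{\mathfrak h}\to\mu^{-1}(0)/\!/G$ is finite. Let $\Omega\subset\mu^{-1}(0)$ be the open set lying over the complement of its image. We must show that $\Omega$ is empty.

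If $v$ is not nilpotent, it is conjugate into the slice $U$ at some $a\ne0$. By (1) and induction, no point $(v,\xi)$ lies in $\Omega$. Hence $\Omega$ lies in the finite union of the conormal bundles of nilpotent orbits. Every smooth subvariety of $\Omega$ is therefore isotropic.

Suppose $p\in\Omega$ has closed orbit, and let $Y=(T^*V)^{G_p}$, a symplectic subspace. The moment map sends $Y$ to $((\mathfrak g/\mathfrak g_p)^*)^{G_p}$. It is submersive at $p$, because $G_p$ is reductive. So $Y\cap\mu^{-1}(0)$ is smooth at $p$, and its tangent space is the symplectic orthogonal of $(\mathfrak gp)^{G_p}$ in $Y$.

This tangent space is isotropic, so it is contained in $(\mathfrak gp)^{G_p}$. It also contains $p$, since the variety is a cone. Thus $p\in\mathfrak gp$, and all homogeneous invariants of positive degree vanish at $p$. This forces $p=0$, a contradiction.

The last assertion follows by graded Nakayama, since $I_+$ and $J_+$ cut out only the origin in $\mu^{-1}(0)/\!/G$. ∎

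### 2.3. A local criterion for nilpotence

Let $X$ be any smooth affine $G$-variety and $N$ an equivariant regular holonomic module on it. Say that $N$ is *nilpotent at* $y\in X/\!/G$ if every closed orbit in $\operatorname{Ch}N$ over $y$ lies in the zero section. Equivalently, all invariants on $T^*X$ of positive fibre degree vanish on $\operatorname{Ch}N$ over $y$.

This condition can be checked on an algebraic or analytic slice at the closed orbit over $y$. Indeed, $\operatorname{Ch}N$ is induced there from the characteristic variety of the restriction, as in (1). By Lemma 1, $\mathcal C(G,V)$ consists exactly of the modules that are nilpotent everywhere.

**Lemma 2.** *Let $\Omega\subset X/\!/G$ be open. Then $N$ is nilpotent at all points of $\Omega$ if and only if every $N_\sigma$ is coherent over $\Omega$.*

*Proof.* We may assume $\Omega=X/\!/G$. Choose a $G$-stable good filtration. Each $(\operatorname{gr}N)_\sigma$ is finite over $\mathbb C[T^*X]^G$. If the invariants of positive degree act nilpotently, it is finite over $\mathbb C[X]^G$, and so is $N_\sigma$.

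Conversely, if $N_\sigma$ is finite over $\mathbb C[X]^G$, its filtration stabilizes. Choose $\sigma$ containing all types in a finite generating subspace of $\operatorname{gr}N$. Invariants of positive degree then act nilpotently on the generators, so they vanish on $\operatorname{Ch}N$. ∎

## 3. Two dualities

Let $\mathcal D=\mathcal D(V)$. Choose orthonormal coordinates $x_i$ and put $E=\sum x_i\partial_i$. We view $J$ as an algebra of constant coefficient operators.

We use the following standard consequences of Fourier transform ([Br, §7]; see also [BNS, §5 and Proposition 12.1]). The category $\mathcal C=\mathcal C(G,V)$ consists of the finitely generated equivariant $\mathcal D$-modules on which $J_+$ acts locally nilpotently. Its objects have finite length and are $E$-locally finite. It has finitely many simple objects. In particular, every object of $\mathcal C(L,V_L)$ has the form $\mathbb C[\mathfrak z]\otimes F$ with $F\in\mathcal C(L,V')$.

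Let $\mathcal A$ be the category of finitely generated equivariant $\mathcal D$-modules $N$ such that every $N_\sigma$ is finite over $I$. By Lemma 2, $\mathcal C\subset\mathcal A$.

**Lemma 3.** *An $E$-locally finite equivariant module $N$ belongs to $\mathcal C$ if and only if, in each $N_\sigma$, the generalized $E$-eigenspaces are finite-dimensional and the real parts of the eigenvalues are bounded below.*

*Proof.* Necessity follows from $\mathcal C\subset\mathcal A$. Conversely, $J_+$ lowers eigenvalues, so it acts locally nilpotently. Every finitely generated equivariant submodule therefore lies in $\mathcal C$.

Each simple object of $\mathcal C$ has a nonzero generalized eigenspace in some isotypic component. The dimension of the corresponding space in $N$ bounds its multiplicity in these submodules. There are finitely many simple objects, so $N$ has finite length. ∎

Let $\dagger$ be the antilinear anti-involution of $\mathcal D$ exchanging $x_i$ and $\partial_i$. For a left module $N$, let $N^\dagger$ be the conjugate vector space, with
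$$\bar n\cdot D=\overline{D^\dagger n},\qquad k\bar n=\overline{kn}\quad(k\in K).$$
This is an equivariant right module. We also write $\dagger$ for the inverse construction. It is Fourier transform combined with the identification $V^*\cong\bar V$. It exchanges $\mathcal C$ with the category of *orbital* right modules, that is, finitely generated equivariant modules supported on the nullcone.

For equivariant left modules put
$$\langle N',N\rangle_G=(N'^\dagger\otimes_{\mathcal D}N)^G.$$
Exchanging the factors gives a natural isomorphism
$$\langle N',N\rangle_G\cong\overline{\langle N,N'\rangle_G}. \tag{3}$$

For $N\in\mathcal C$, let $N^\vee$ be the space of $K$-finite, $E$-finite antilinear functionals on $N$, with $(D\lambda)(n)=\lambda(D^\dagger n)$. By Lemma 3, $\vee$ is an exact involutive duality of $\mathcal C$. By construction,
$$\operatorname{Hom}(N,N'^\vee)=\langle N',N\rangle_G^*\qquad(N,N'\in\mathcal C). \tag{4}$$
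Transport $\vee$ to orbital right modules by $\dagger$.

The second duality comes from the following theorem of Kashiwara [K2]. For a regular holonomic module $N$ on a complex manifold, let $N^h$ be the sheaf of maps $f$ from $N$ to distributions satisfying $f(Dn)=\bar Df(n)$. Let holomorphic operators act on the values of $f$. Then $N^h$ is regular holonomic, and $N\mapsto N^h$ corresponds to Verdier duality followed by complex conjugation of coefficients.

For an algebraic regular holonomic module on $V$, apply this to its direct image on the projective completion. We obtain an algebraic module $N^h$ on $V$. For algebraic sections $f$ and $n$, the distribution $f(n)$ has moderate growth at infinity, so it is tempered. The functor $h$ preserves equivariance, supports and singular supports. By naturality, the pairing $(f,n)\mapsto f(n)$ is equivariant.

**Proposition 4.** *On $\mathcal C$, and on orbital right modules, there is a natural isomorphism $N^h\cong N^\vee$.*

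*Proof.* For $N\in\mathcal C$, define
$$\Phi(f)(n)=\int_V f(n)\,e^{-|v|^2}\,dv.$$
We have $\partial_i e^{-|v|^2}=-\bar x_i e^{-|v|^2}$ and $\bar\partial_i e^{-|v|^2}=-x_i e^{-|v|^2}$. Integration by parts gives
$$\Phi(\partial_if)(n)=\Phi(f)(x_in),\qquad \Phi(x_if)(n)=\Phi(f)(\partial_in).$$
The Gaussian is $K$-invariant, and $f$ is $K$-finite and $E$-finite. So $\Phi$ is a natural morphism $N^h\to N^\vee$.

If $f$ lies in its kernel, so does $pf$ for every polynomial $p$. Thus $f(n)$ annihilates all functions $p\,\overline{p'}e^{-|v|^2}$. These span a dense subspace of the Schwartz space, so $f(n)=0$ for all $n$. Hence $\Phi$ is injective. Its source and target both have the length of $N$, so it is bijective.

For right modules, use distributional densities. The same argument applies, except that it produces the anti-involution $x_i\leftrightarrow-\partial_i$. Composing with the operator $e^{\pi iE}$ removes the sign. ∎

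## 4. Proof of Theorem A

### 4.1. Restriction by completion

Use coordinates on $V_L$ centred at $a$. In this subsection $E$ is their Euler operator, and $\mathfrak m\subset\mathbb C[V_L]^L$ is the ideal of the centre.

For $N\in\mathcal A$, let $N_U$ be its restriction to $U$. Let $\widehat N$ be obtained by completing each $L$-isotypic component of $N_U$ at $\mathfrak m$. This is an $L$-equivariant $\mathcal D(V_L)$-module. By the slice theorem, for each representation $\sigma$ of $G$,
$$\widehat N_\sigma=\text{the completion of }N_\sigma\text{ at }\pi(a). \tag{5}$$
Every irreducible $L$-module occurs in some such $\sigma$. So all isotypic components of $\widehat N$ are finite over the completed invariant ring, and $N\mapsto\widehat N$ is exact.

On the finite-dimensional space $\mathfrak m^k\widehat N_\sigma/\mathfrak m^{k+1}\widehat N_\sigma$, the eigenvalues of $E$ have real part at least $k$ plus a constant. Hence $\widehat N_\sigma$ is the product of its generalized eigenspaces. These are finite-dimensional, with eigenvalues whose real parts are bounded below.

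Define $\operatorname{Res}_aN$ to be the submodule of $E$-finite vectors in $\widehat N$. Its completion is $\widehat N$. By Lemma 3, we obtain an exact functor
$$\operatorname{Res}_a:\mathcal A\to\mathcal C(L,V_L).$$

**Lemma 5.** *If $N\in\mathcal A$ is holonomic, then $\operatorname{Res}_aN$ is the associated graded module of $N_U$ for its Kashiwara–Malgrange filtration at $a$.*

*Proof.* Index this decreasing filtration $\mathsf V^\bullet$ so that the eigenvalues of $E$ on $\operatorname{gr}^k$ have real part in $[k,k+1)$. It is $L$-stable by uniqueness. For large $k_0$, we have $\mathsf V^{k_0+k}=\mathfrak n^k\mathsf V^{k_0}$, where $\mathfrak n\subset\mathbb C[U]$ is the ideal of $a$.

The module $\mathsf V^{k_0}$ is finitely generated over the operators preserving the $\mathfrak n$-adic filtration. So its image in $\widehat N$ involves only eigenvalues with real part at least some constant $r$. The image of $\mathsf V^{k_0+k}$ then involves only real parts at least $r+k$.

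On each $(N_U)_\sigma$, the filtration $\mathsf V$ therefore tends to zero $\mathfrak m$-adically. Conversely, each of its terms contains some $\mathfrak m^j(N_U)_\sigma$, by finite generation. The two completions agree, and their $E$-finite vectors form $\bigoplus_k\operatorname{gr}^kN_U$. ∎

By [K1], on $\mathcal C$ this functor is Verdier specialization of the restriction to the slice, as in the introduction. Specialization and non-characteristic restriction commute with Verdier duality and with conjugation. Proposition 4 gives
$$\operatorname{Res}_a(N^\vee)\cong(\operatorname{Res}_aN)^\vee\qquad(N\in\mathcal C). \tag{6}$$

### 4.2. Induction

Let $F\in\mathcal C(L,V_L)$ and $R=F^\dagger$. View $R$ as a right module on $U$, supported on $a+\mathcal N_L$. Then
$$R_a=(\mathbb C[G]\otimes R)^L$$
is an equivariant right $\mathcal D$-module on $\widetilde U=G\times_LU$. The canonical bundle of $\widetilde U$ restricts to that of $U$ twisted by $\varepsilon$. Therefore the perverse sheaf of $R_a$ restricts on $U$ to that of $R\otimes\varepsilon$.

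Regard $R_a$ as a module on $V$, by direct image. It is supported on
$$\pi^{-1}\pi(a)=G\times_L(a+\mathcal N_L).$$
The functor $R\mapsto R_a$ is exact and preserves simplicity.

For a good filtration, $(\operatorname{gr}R_a)_\sigma$ is finite over $I\otimes J$ by Lemma 1. It is killed by an ideal of finite codimension in $I$, so it is finite over $J$. Hence
$$Q_aF:=(R_a)^\dagger$$
is a holonomic object of $\mathcal A$. Define the exact functor
$$\operatorname{Ind}_aF=\operatorname{Res}_0Q_aF.$$

We check that this is the functor in the introduction. Transport the filtration of $Q_aF$ at $0$ to $R_a$, and form
$$\Lambda=\bigoplus_k\mathsf V^kR_a\,t^{-k}\subset R_a[t^{\pm1}].$$
Let $x_i$ and $\partial_i$ act through $tx_i$ and $t^{-1}\partial_i$, and put $s=t\partial_t+E$. Then $R_a[t^{\pm1}]$ is the family of dilates of $R_a$, and $s$ is its logarithmic derivative in the parameter.

The lattice $\Lambda$ is finitely generated over $\mathcal D[t]$ and stable under $s$. On $\Lambda/t\Lambda=\operatorname{gr}R_a$, the operator $s$ is killed by a polynomial whose roots have real part in $[0,1)$. So $\Lambda/t\Lambda$ is the nearby cycle module [K1]. By Lemma 5, it equals $(\operatorname{Ind}_aF)^\dagger$.

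Nearby cycles and $R\mapsto R_a$ commute with Verdier duality and conjugation; here we use $\varepsilon^2=1$. Proposition 4 for orbital modules gives
$$\operatorname{Ind}_a(F^\vee)\cong(\operatorname{Ind}_aF)^\vee. \tag{7}$$

### 4.3. The adjunctions

**Lemma 6.** *For $F\in\mathcal C(L,V_L)$ and $N\in\mathcal A$, there is a natural isomorphism*
$$\langle Q_aF,N\rangle_G\cong\langle F,\operatorname{Res}_aN\rangle_L.$$

*Proof.* Let $\widetilde N$ be the pullback of $N$ to $\widetilde U$. Since $\widetilde U\to V$ is étale,
$$R_a\otimes_{\mathcal D(V)}N=R_a\otimes_{\mathcal D(\widetilde U)}\widetilde N.$$
This is the space of coinvariants of $R_a\otimes_{\mathcal O}\widetilde N$ under all vector fields.

The vector fields are generated by $\mathfrak g$ and the fields tangent to the fibres of $\widetilde U\to G/L$. Taking $\mathfrak g$-coinvariants does not change $G$-invariants. The coinvariants under the vertical fields form an equivariant quasicoherent sheaf on $G/L$, with fibre $R\otimes_{\mathcal D(U)}N_U$. By Frobenius reciprocity,
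$$\langle Q_aF,N\rangle_G=(R\otimes_{\mathcal D(U)}N_U)^L.$$
Finally, $R$ is $\mathfrak m$-power torsion, so this depends only on $\widehat N$. We may therefore replace $N_U$ by $\operatorname{Res}_aN$. ∎

Let $N\in\mathcal C$, so that $Q_0N=N$. Apply Lemma 6 first at $0$ and then at $a$, using the symmetry (3):
$$\langle\operatorname{Ind}_aF,N\rangle_G
\cong\overline{\langle N,\operatorname{Res}_0Q_aF\rangle_G}
\cong\overline{\langle N,Q_aF\rangle_G}
\cong\langle F,\operatorname{Res}_aN\rangle_L.$$
By (3) and (4), this gives natural isomorphisms
$$\operatorname{Hom}(N,(\operatorname{Ind}_aF)^\vee)\cong\operatorname{Hom}(\operatorname{Res}_aN,F^\vee),$$
$$\operatorname{Hom}(\operatorname{Ind}_aF,N^\vee)\cong\operatorname{Hom}(F,(\operatorname{Res}_aN)^\vee).$$
Together with (6) and (7), these are the two adjunctions. Theorem A is proved. ∎

## 5. Proof of Theorem B

### 5.1. Sheaves over one stratum

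By (2), an equivariant perverse sheaf on $\pi^{-1}(S)$ is a $\Gamma$-equivariant perverse sheaf on $\mathfrak z^\circ\times\mathcal N_L$. It is nilpotent along $S$ if and only if, locally on $\mathfrak z^\circ$, it is the product of a constant sheaf and a bi-orbital sheaf.

Indeed, the fibre coordinates of $T^*\mathfrak z^\circ$ are $L$-invariants of positive fibre degree. Their vanishing on the singular support means local constancy along $\mathfrak z^\circ$ [KS, Proposition 5.4.5]. The remaining invariants express that the fibre has nilpotent singular support.

Call such a sheaf a *family*. A family is determined by its fibre $N_a$ and its equivariant monodromy. Subfamilies correspond to subobjects of $N_a$ stable under monodromy.

Let $F$ be simple and bi-orbital. For $w\in W_F$, choose a lift to $\Gamma$ and an isomorphism between $F$ and its transform under that lift. By Schur's lemma, these choices compose up to scalars. Parallel transport therefore makes $\operatorname{Hom}_L(F,N_a)$ a module over a twisted group algebra $\mathbb C_c[B_F]$, with $c$ inflated from $W_F$.

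By Clifford theory, this gives an equivalence between finite-dimensional $\mathbb C_c[B_F]$-modules and families whose fibre is a direct sum of $W_L$-conjugates of $F$. Explicitly, $\rho$ determines a local system $\mathcal L_\rho$ on $\mathfrak z^\circ$ and a $\Gamma_F$-equivariant structure on $\mathcal L_\rho\boxtimes F$, where $\Gamma_F$ is the preimage of $W_F$. The corresponding family is its direct image under the finite covering
$$G\times_{\Gamma_F}(\mathfrak z^\circ\times\mathcal N_L)\longrightarrow\pi^{-1}(S). \tag{8}$$
Its minimal extension is $\operatorname{IC}(L,F,\rho)$.

For any $N\in\mathcal A$, write $\operatorname{Res}_aN=\mathbb C[\mathfrak z]\otimes N_a$, and let $\Sigma(N)=\pi(\operatorname{Supp}N)$. By (5), the formal germ of $\Sigma(N)$ at $\pi(a)$ is that of $\mathfrak z\times\Sigma(N_a)$. Thus $\Sigma(N)$ is a union of closures of strata.

Put $d=\dim S$. If $N\in\mathcal C$ and $\dim\Sigma(N)\le d$, then near $S$ the sheaf $N$ is supported over $S$. Its restriction there is a family with fibre $N_a$.

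### 5.2. The size of an induced object

Fix a simple bi-orbital $F$, and put $Q=Q_a(\mathbb C[\mathfrak z]\otimes F)$ and $P=\operatorname{Res}_0Q=\operatorname{Ind}_aF$. The spaces $F_\sigma=\operatorname{Hom}_L(\sigma,F)$ are finite-dimensional, since they are finite over $\mathbb C[V']^L$ and supported at its origin.

**Lemma 7.** *We have $\Sigma(P)=\bar S$. For every representation $\sigma$ of $G$,*
$$\dim(P_a)_\sigma=|W_L|\dim F_\sigma.$$

*Proof.* Here $R=\operatorname{Sym}\mathfrak z\otimes F^\dagger$, whose first factor is a delta-function module on $\mathfrak z$. Give $R$ a product good filtration, and induce it to $R_a$.

The associated graded of an isotypic component is $\operatorname{Sym}\mathfrak z$ tensored with a finite-dimensional module supported at the origin of $T^*V'/\!/L$. By (1), it is an iterated extension of copies of $\mathbb C[\{a\}\times\bar{\mathfrak z}]$, on which $J$ acts by restriction.

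Now apply $\dagger$. The $I$-module $Q_\sigma$ has a good filtration whose associated graded is an iterated extension of $\dim F_\sigma$ copies of $\mathbb C[\mathfrak z]$. When $Q_\sigma\ne0$, its support consequently has asymptotic cone $\bar S$.

Choose $\sigma$ containing the types of generators of $Q$. Then the support of $Q_\sigma$ is $\Sigma(Q)$, which is already a cone by §5.1. Hence $\Sigma(Q)=\bar S$.

For any $\sigma$, compare the leading terms of the Hilbert functions. The modules $Q_\sigma$ and $\operatorname{gr}Q_\sigma$ have the same length at the generic point of $\bar S$. This length is $|W_L|\dim F_\sigma$, since $\mathfrak z\to\bar S$ has degree $|W_L|$.

The graded module $P_\sigma$ has the same completion at $0$ as $Q_\sigma$. So it has the same support and generic length. By (5) at $a$, that length is $\dim(P_a)_\sigma$. ∎

### 5.3. Parts 1 and 2

By Theorem A, $P$ has no nonzero subobject or quotient killed by $\operatorname{Res}_a$. Hence $P$ is the minimal extension of its family over $S$.

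Let $u:F\to P_a$ be the unit of adjunction. Suppose a subfamily has fibre containing $u(F)$. Its minimal extension is a subobject $P'\subset P$. By adjunction, the identity of $P$ factors through $P'$. So $P'=P$.

It follows that $P_a$ is the sum of the monodromy translates of $u(F)$. It is therefore a direct sum of conjugates of $F$. Thus $P=\operatorname{IC}(L,F,\rho_0)$, where
$$\rho_0=\operatorname{Hom}_L(F,P_a)=\operatorname{End}(P),$$
and $u$ generates $\rho_0$.

For a representation $\sigma$ of $G$, all conjugates of $F$ have the same multiplicity $\dim F_\sigma$. Choose $\sigma$ with $F_\sigma\neq0$. Lemma 7 gives
$$[W_L:W_F]\dim\rho_0=|W_L|.$$
Hence $\dim\rho_0=|W_F|$.

For $N\in\mathcal C$ with $\dim\Sigma(N)\le d$, the action of $\mathbb C_c[B_F]$ on $\operatorname{Hom}(P,N)=\operatorname{Hom}_L(F,N_a)$ is natural in $N$. Therefore
$$\beta\cdot f=f\circ(\beta\cdot u).$$
So $\beta\mapsto\beta\cdot u$ is a surjective algebra homomorphism onto $\mathcal H(L,F)$, and all these modules factor through it. This proves part 1. It also proves one direction of
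$$\operatorname{IC}(L,F,\rho)\in\mathcal C\quad\Longleftrightarrow\quad\rho\text{ factors through }\mathcal H(L,F). \tag{9}$$
For the other direction, write $\rho$ as a quotient of a free $\mathcal H(L,F)$-module. Minimal extension preserves surjections, so $\operatorname{IC}(L,F,\rho)$ is a quotient of a sum of copies of $P$.

Now let $N$ be any character sheaf. Then $\Sigma(N)$ is irreducible, so it equals $\bar S$ for a unique stratum. The sheaf $N$ is the minimal extension of a simple family over $S$. The translates of any simple subobject $F\subset N_a$ span $N_a$. Thus $N=\operatorname{IC}(L,F,\rho)$ with $\rho$ simple.

The sheaf determines the $W_L$-orbit of $F$ and, once $F$ is chosen, the module $\rho$. Together with (9), this proves part 2.

### 5.4. Part 3

Let $H$ be a wall, $b\in H$ generic, and $M=G_b$. Then $H=\mathfrak h^M$. Apply part 1 to $(M,V_M)$ and the same pair $(L,F)$.

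In this representation, the open part of $\mathfrak z$ is $\mathfrak z\setminus H$. The stabilizer of $F$ is cyclic of order $e_H$, and the braid group is $\mathbb Z$. The Hecke algebra is therefore $\mathbb C[T^{\pm1}]/(p_H)$ for a polynomial of degree $e_H$ with nonzero constant term. This defines $p_H$, and $T_H$ is the image of the generator $T$.

Let $\rho$ be finite-dimensional and put $N=\operatorname{IC}(L,F,\rho)$. This sheaf is nilpotent along $S$. We examine the rest of $\bar S$ in two steps.

*Codimension one.* Let $y$ belong to a stratum of dimension $d-1$ in $\bar S$. Over a small analytic neighbourhood of $y$, the covering (8) splits according to the points of $\mathfrak z/W_F$ above $y$. The sheaf $N$ splits accordingly.

Each such point is represented by a generic point $b$ of a wall $H$. On the slice at $b$, the corresponding summand is the sheaf
$$\operatorname{IC}_M(L,F,\rho|_{T_H})$$
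formed in $V_M$. This sheaf is translation invariant along $H$, and it is nilpotent along the other stratum in its support. So it is nilpotent at $b$ exactly when it lies in $\mathcal C(M,V_M)$. By (9), this means $p_H(T_H)\rho=0$.

Thus the wall relations hold if and only if $N$ is nilpotent along all strata of codimension one in $\bar S$.

*Higher codimension.* Assume the wall relations. Let $j:\Omega\hookrightarrow V/\!/G$ be the complement of the strata of codimension at least two in $\bar S$. By Lemma 2, every $N_\sigma|_\Omega$ is coherent.

No nonzero section of $N_\sigma$ is supported on a proper closed subset of $\bar S$. Such a section would generate a submodule of $N$ whose family over $S$ is zero. This is impossible for a minimal extension.

Hence $N_\sigma$ embeds in $j_*(N_\sigma|_\Omega)$, and its only possible associated point is the generic point of $\bar S$. Grothendieck's finiteness theorem [EGA, 5.11.1] says that this direct image is coherent when the omitted set has codimension at least two in the closure of each associated point. So $N_\sigma$ is coherent. By Lemma 2, $N$ is nilpotent everywhere.

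We have shown that $N\in\mathcal C$ if and only if the wall relations hold. With (9), this proves Theorem B. ∎

## 6. Proof of Theorem C

### 6.1. Symmetric pairs

The little Weyl group preserves a real form of $\mathfrak h$, and the subspaces $\mathfrak z$ are real. Hence $e_H\le2$.

**Lemma 8.** *If $e_H=2$, the two roots of $p_H$ are equal or opposite.*

*Proof.* Replace $(G,V)$ by the slice along $H$ and remove its trivial summand. Then $\dim\mathfrak z=1$. There is an invariant nondegenerate quadratic form $\phi$ on $V$ that is nonzero on $\mathfrak z$. Together with its Laplacian $\Delta$, it generates a copy of $\mathfrak{sl}_2$ in $\mathcal D^G$, with semisimple element $h=E+\frac12\dim V$.

By the Jacobson–Morozov theorem for symmetric pairs, every nilpotent vector has weight two under some cocharacter of $G$. So dilation monodromy has square one on every equivariant local system on a nilpotent orbit. Applying $\dagger$, all eigenvalues of $h$ on objects of $\mathcal C$ lie in $\frac12\mathbb Z$. Accordingly, write
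$$P=P^0\oplus P^{1/2},$$
separating the eigenvalues in $\mathbb Z$ from those in $\frac12+\mathbb Z$.

By Lemma 7, each $P_\sigma$ is finite over $\mathbb C[\phi]$. Normalize the Casimir to act by $(\lambda-1)^2$ on a module of lowest weight $\lambda$. It is then killed on $P^0_\sigma$ by a polynomial with roots in $\mathbb Z$, and on $P^{1/2}_\sigma$ by one with roots in $\frac14+\mathbb Z$. Thus the projection $\widehat P_\sigma\to\widehat{P^0_\sigma}$ is a polynomial in the Casimir.

The module $Q$ is simple. It therefore embeds, with dense image, in its nonzero completion $\widehat P$ at $0$. The projection preserves every $Q_\sigma$, so it splits $Q$. Hence $P=P^0$ or $P=P^{1/2}$. In either case, $e^{2\pi iE}$ has a single eigenvalue on $P$.

On $\mathfrak z^\circ\times V'$ we have $E=E_{\mathfrak z}+E_{V'}$. By Schur's lemma, $e^{2\pi iE_{V'}}$ is a scalar on $F$. So the monodromy around $0\in\mathfrak z$ has a single eigenvalue on $\rho_0$. This monodromy is a scalar multiple of $T_H^2$. The two roots of $p_H$ therefore have equal squares. ∎

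For a symmetric pair, $\mathfrak z^\circ$ is the complement of a real hyperplane arrangement. Let $\mathfrak z^{\rm reg}$ be the complement of the mirrors of $W^\circ$ alone. There is a surjection
$$B_F\longrightarrow\pi_1^{\rm orb}(\mathfrak z^{\rm reg}/W_F)=\operatorname{Br}(W^\circ)\rtimes C.$$
Its kernel is normally generated by loops around the remaining walls. These have $e_H=1$, so their loops are scalars in $\mathcal H(L,F)$.

Thus $\mathcal H(L,F)$ is generated by units $T_s,T_\gamma$ satisfying the relations of $\operatorname{Br}(W^\circ)\rtimes C$ up to scalars. By Lemma 8, we can rescale $T_s$ to obtain the stated quadratic relation.

Define $T_w$ using a reduced expression of $w$. By Matsumoto's theorem and the quadratic relations, the span of the $T_wT_\gamma$ is stable under the generators. So these $|W_F|$ elements span the algebra. They form a basis by Theorem B(1). This proves part 1.

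### 6.2. Symmetric varieties

Let $G=\widetilde G^\theta$ act by conjugation on
$$X=\{g\theta(g)^{-1}:g\in\widetilde G\}\cong\widetilde G/G.$$
Let $A$ be a maximal $\theta$-split torus. The closed orbits are those meeting $A$, and $X/\!/G$ is the quotient of $A$ by the little Weyl group [Ri].

For $a\in A$, put $L=G_a$ and $V_L=\mathfrak p^{\operatorname{Ad}a}=\mathfrak z\oplus V'$, with $\mathfrak z=V_L^L$. This is the isotropy representation of a symmetric pair for the centralizer of $a$. The map $v\mapsto a\exp v$ gives an analytic slice. By Lemma 1 for these slices, the closed orbits in the zero moment fibre of $T^*X$ consist of semisimple covectors. Hence nilpotence everywhere, in the sense of §2.3, is equivalent to nilpotent singular support.

Put
$$Z=a\exp\mathfrak z,\qquad Z^\circ=\{b\in Z:G_b=L\},\qquad\Gamma=N_G(Z).$$
Define $W_L$, $W_F$ and $S$ as before. The walls are the codimension one components of $Z\setminus Z^\circ$.

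All points of $Z^\circ$ are killed by the same restricted roots, so they have the same slice $V_L$. An element of $G$ carrying one such point to another preserves $L$, $V_L$ and $\mathfrak z$, and hence preserves $Z$. The slice theorem gives the analogue of (2):
$$G\times_\Gamma(Z^\circ\times\mathcal N_L)\cong\pi^{-1}(S),\qquad (g,b,n)\mapsto g\,b\exp(n)\,g^{-1}.$$
Families and the sheaves $\operatorname{IC}(Z,F,\rho)$ are therefore defined as in §5.1.

A sheaf with nilpotent singular support is locally constant in the $\mathfrak z$-directions of every slice, by the argument of §5.1. Its support therefore projects onto a union of closures of strata. If the sheaf is simple, it is the minimal extension of a simple family. As in §5.3, it equals $\operatorname{IC}(Z,F,\rho)$ for a triple that is unique up to conjugacy.

It remains to decide which $\rho$ occur. Near a generic point $b$ of a wall,
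$$b\exp(\zeta)\exp(n)=b\exp(\zeta+n)\qquad(\zeta\in\mathfrak z,\ n\in\mathcal N_L),$$
because $\mathfrak z$ commutes with $V_L$. So the exponential slice identifies the situation with the linear one in the first step of §5.4. Nilpotence in codimension one is therefore equivalent to the wall relations. The second step of §5.4 uses only Lemma 2, which holds on $X$. Hence these relations are necessary and sufficient.

Finally, the proof of Lemma 8 does not require the groups to be connected, so it applies to these slices. This proves part 2. ∎

## 7. Applications to the Harish-Chandra module

Assume that $G$ is connected, $V$ is stable and $a$ is generic. Then $V'=0$, and $\mathcal C(L,V_L)$ is the semisimple category of representations of $L/L^\circ$. Also $\varepsilon=\det_V|_L$. Let $A_\kappa$ and $\mathcal G_0$ be the spherical Cherednik algebra and the Harish-Chandra module of [BNS], at twist zero.

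**Corollary D.**

1. *For every irreducible representation $\chi$ of $L/L^\circ$, the object $\operatorname{Ind}_a\chi$ is projective and injective in $\mathcal C$. It is a minimal extension from the open stratum, and it is semisimple if and only if $\mathcal H(L,\chi)$ is.*
2. *If $A_\kappa$ is simple, then $\mathcal G_0\cong\operatorname{Ind}_a\mathbf 1$. That is, $\mathcal G_0$ is the Fourier transform of the nearby cycle sheaf with coefficients in $\varepsilon$.*

*Proof.* A functor with exact adjoints on both sides preserves projectives and injectives. The rest of part 1 follows from Theorem B(1).

By Theorem A and (5), $\operatorname{Hom}(\operatorname{Ind}_a\mathbf1,N)$ is naturally the fibre of $N^G$ at $\pi(a)$. This is the vector space underlying the geometric KZ functor of [BNS]. When $A_\kappa$ is simple, that functor is represented by $\mathcal G_0$ [BNS, Proposition 12.11]. Part 2 follows from Yoneda's lemma. ∎

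Part 1 needs no simplicity hypothesis. Part 2 proves [BNS, Conjecture 12.6] as stated whenever $\varepsilon=1$, in particular for all symmetric spaces and whenever $G\subset SL(V)$. If $\varepsilon\ne1$, the twist is necessary, because $\operatorname{Ind}_a\mathbf1\not\cong\operatorname{Ind}_a\varepsilon$ by Theorem B.

The approach of [BNS] uses the radial parts map. Its kernel consists of the invariant operators that annihilate $\mathbb C[V]^G$. Question 7.9 of [BNS] asks whether this kernel can be larger than $(\mathcal D\mathfrak g)^G$; for symmetric spaces see [LS, Conjecture C2]. It can, even in rank one, contrary to the assertion in [BNS, Remark 13.6].

**Proposition E.** *For the symmetric pair $(\mathfrak f_4,\mathfrak{so}_9)$, the kernel of the radial parts map is strictly larger than $(\mathcal D\mathfrak g)^G$.*

*Proof.* Here $G=\operatorname{Spin}_9$, the space $V$ is the 16-dimensional spin representation, and $\mathbb C[V]^G=\mathbb C[\phi]$ with $\phi=\sum x_i^2$. Since
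$$\Delta\phi^{k+1}=(2k+2)(2k+16)\phi^k,$$
the invariant operator $D=\Delta\circ\phi-(E+2)(E+16)$ lies in the kernel.

Let $O$ be the orbit of highest weight vectors. It is the punctured cone over the spinor tenfold, whose canonical bundle is $\mathcal O(-8)$. Hence $O$ has a $G$-invariant volume form of degree $8$. Divide it by the constant volume form of $V$. This gives a nonzero section $u$ of the delta-function module of $O$ in $V\setminus\{0\}$, satisfying
$$\mathfrak gu=0,\qquad\phi u=0,\qquad Eu=-8u.$$
Then $Du=48u\ne0$, so $D\notin\mathcal D\mathfrak g$. ∎

## References

- **[BE]** R. Bezrukavnikov, P. Etingof, *Parabolic induction and restriction functors for rational Cherednik algebras*, Selecta Math. 14 (2009).
- **[BLLT]** M. Bulois, C. Lehn, M. Lehn, R. Terpereau, *Towards a symplectic version of the Chevalley restriction theorem*, arXiv:1604.04121.
- **[BNS]** G. Bellamy, T. Nevins, J. T. Stafford, *Invariant holonomic systems on symmetric spaces and other polar representations*, arXiv:2109.11387.
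- **[Br]** J.-L. Brylinski, *Transformations canoniques, dualité projective, théorie de Lefschetz, transformations de Fourier et sommes trigonométriques*, Astérisque 140–141 (1986).
- **[CVX]** T.-H. Chen, K. Vilonen, T. Xue, *Springer correspondence for the split symmetric pair in type A*, Compos. Math. 154 (2018).
- **[DK]** J. Dadok, V. Kac, *Polar representations*, J. Algebra 92 (1985).
- **[EGA]** A. Grothendieck, *Éléments de géométrie algébrique IV, seconde partie*, Publ. Math. IHÉS 24 (1965).
- **[Gi]** V. Ginzburg, *Admissible modules on a symmetric space*, Astérisque 173–174 (1989).
- **[Gr]** M. Grinberg, *A generalization of Springer theory using nearby cycles*, Represent. Theory 2 (1998).
- **[GVX]** M. Grinberg, K. Vilonen, T. Xue, *Nearby cycle sheaves for stable polar representations*, arXiv:2012.14522.
- **[HK]** R. Hotta, M. Kashiwara, *The invariant holonomic system on a semisimple Lie algebra*, Invent. Math. 75 (1984).
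- **[HL]** R. Howlett, G. Lehrer, *Induced cuspidal representations and generalised Hecke rings*, Invent. Math. 58 (1980).
- **[K1]** M. Kashiwara, *Vanishing cycle sheaves and holonomic systems of differential equations*, Lecture Notes in Math. 1016 (1983).
- **[K2]** M. Kashiwara, *Regular holonomic D-modules and distributions on complex manifolds*, Adv. Stud. Pure Math. 8 (1987).
- **[KS]** M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- **[Lo]** I. Losev, *Finite-dimensional quotients of Hecke algebras*, Algebra Number Theory 9 (2015).
- **[LS]** T. Levasseur, J. T. Stafford, *Invariant differential operators on the tangent space of some symmetric spaces*, Ann. Inst. Fourier 49 (1999).
- **[LSA]** I. Losev, S. Shelley-Abrahamson, *On refined filtration by supports for rational Cherednik categories O*, Selecta Math. 24 (2018).
- **[LTVX]** W. Liu, C.-C. Tsai, K. Vilonen, T. Xue, *Cuspidal character sheaves on graded Lie algebras*, arXiv:2409.04030.
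- **[Lu]** G. Lusztig, *Intersection cohomology complexes on a reductive group*, Invent. Math. 75 (1984); *Fourier transforms on a semisimple Lie algebra over $\mathbb F_q$*, Lecture Notes in Math. 1271 (1987).
- **[LVX]** W. Liu, K. Vilonen, T. Xue, *Cuspidal character sheaves on graded Lie algebras II*, arXiv:2512.20472.
- **[Ri]** R. W. Richardson, *Orbits, invariants, and representations associated to involutions of reductive groups*, Invent. Math. 66 (1982).
- **[SV]** W. Schmid, K. Vilonen, *Hodge theory and unitary representations of reductive Lie groups*, in *Frontiers of Mathematical Sciences*, International Press, 2011.
- **[VX]** K. Vilonen, T. Xue, *Character sheaves for classical symmetric pairs*, arXiv:1806.02506.
- **[X]** T. Xue, *Cuspidal character sheaves on graded exceptional Lie algebras: stable gradings*, arXiv:2605.21039.
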